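\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mob}{\mathrm{Mob}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}

\title[Thermodynamic formalism and regularity of dimension]{Thermodynamic formalism and the regularity of Hausdorff dimension for geometrically finite Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hausdorff dimension of the limit set of a convex cocompact Kleinian group depends real analytically on the group. We show that this fails for geometrically finite groups acting on hyperbolic space of dimension at least four, and we determine how much regularity survives. Along a smooth type-preserving deformation whose cusps do not degenerate, the dimension $\delta$ is of class $C^\beta$ for every $\beta<2\delta-k$, where $k$ is the largest rank of a cusp. For rank one translation cusps and $\delta<3/2$, a singular term of order exactly $2\delta-1$ appears if and only if the deformation twists a cusp. We also give a real analytic family of groups, parametrized by the angle of a screw motion, whose dimension is infinitely differentiable precisely at the irrational multiples of $2\pi$. The proofs use an induced system and the implicit function theorem.
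\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a non-elementary discrete group of isometries of the hyperbolic space $\mathbb{H}^{d+1}$. Its orbits accumulate on a compact subset $\Lambda$ of the sphere at infinity, the limit set. If $\Gamma$ is geometrically finite, then the Hausdorff dimension $\delta$ of $\Lambda$ is also the exponential growth rate of the orbits. For groups without cusps, $\delta$ is a real analytic function of the group. This goes back to Ruelle \cite{Ru82}, was extended by Anderson and Rocha \cite{AR}, and holds for all convex cocompact groups in every dimension by Bridgeman, Canary, Labourie and Sambarino \cite{BCLS}. When there are cusps, $\delta$ can jump if a parabolic element becomes loxodromic (see McMullen \cite{Mc}), so one restricts to deformations that preserve parabolicity. Two questions then remain. Does Ruelle's theorem hold for such deformations of geometrically finite groups? If it does not, how regular is $\delta$?

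In this paper, we answer the first question in the negative for every $d\geq3$, and we answer the second by an exponent that cannot be improved in general. The obstruction comes from the rotational part of a parabolic element.

We identify the isometry group of $\mathbb{H}^{d+1}$ with the group $\Mob(d)$ of all M\"obius transformations of $\R^d\cup\{\infty\}$. Let $\Gamma<\Mob(d)$ be non-elementary and geometrically finite in the sense of \cite{Bo93}, with at least one cusp. A maximal parabolic subgroup $P$ of $\Gamma$ contains a free abelian group of finite index, whose rank is called the rank of $P$. We denote by $k$ the largest of these ranks, and we fix a word length $|\cdot|$ on each $P$.

A \emph{deformation} of $\Gamma$ is a family of injective homomorphisms $\rho_u:\Gamma\to\Mob(d)$, with $u$ in a neighborhood of $0\in\R^l$, having the following properties: $\rho_0$ is the inclusion, $u\mapsto\rho_u(\gamma)$ is $C^\infty$ for every $\gamma$, each $\rho_u(\Gamma)$ is discrete and geometrically finite, and $\rho_u(\gamma)$ is parabolic if and only if $\gamma$ is. We write $\delta(u)$ for the Hausdorff dimension of the limit set of $\rho_u(\Gamma)$.

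We call the deformation \emph{uniform} if for every maximal parabolic subgroup $P$ there are a $C^\infty$ family $c_u\in\Mob(d)$ and a constant $C\geq1$ such that, for all small $u$ and all $h\in P$,
\begin{equation}\label{eq uniform}
\begin{gathered}
c_u^{-1}\rho_u(h)c_u(x)=R_u(h)x+a_u(h)\quad\text{with } R_u(h)\in O(d),\\
|a_u(h)|\geq C^{-1}|h|-C.
\end{gathered}
\end{equation}
For each single $u$ such a bound holds by Bieberbach's theorem, so the condition only asks for uniformity. Without it $\delta$ need not be continuous (Proposition \ref{prop jump}).

Suppose that $l=1$ and that $P$ is generated by one element $h$ with $R_0(h)=\mathrm{id}$. We say that $P$ is \emph{twisted} if
\[
\Big(\frac{d}{du}\Big|_{u=0}R_u(h)\Big)\,a_0(h)\neq0 .
\]
This does not depend on the choice of $c_u$, and it is invariant under conjugation of $P$. Our first theorem is the following.

\begin{thm}\label{thm main}
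Let $(\rho_u)$ be a uniform deformation of $\Gamma$ and put $\delta_0:=\delta(0)$.
\begin{itemize}
\item[(M1)] For every $0<\beta<2\delta_0-k$, the function $\delta$ is of class $C^\beta$ on a neighborhood of $0$.
\item[(M2)] Assume that $l=1$, that $\delta_0<3/2$, and that every maximal parabolic subgroup is generated by one element $h$ with $R_0(h)=\mathrm{id}$. Then there are $\ell\in\R$ and $c\geq0$ such that
\[
\delta(u)=\delta_0+\ell u+c|u|^{2\delta_0-1}+o(|u|^{2\delta_0-1})\quad\text{as }u\to0 .
\]
Moreover, $c>0$ if and only if some maximal parabolic subgroup is twisted.
\end{itemize}
\end{thm}

One always has $2\delta_0>k$, so (M1) is never empty. To see that twisting occurs, write $\R^3=\C\times\R$. For $\theta\in\R$ and $0<r<1/10$ we define
\[
h_\theta(z,t):=(e^{i\theta}z+1,\ t+1),\qquad \iota_r(x):=\frac{r^2x}{|x|^2},\qquad \Gamma_{\theta,r}:=\langle h_\theta,\iota_r\rangle ,
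\]
and we denote by $\delta_r(\theta)$ the Hausdorff dimension of the limit set of $\Gamma_{\theta,r}$. The subgroup $\langle h_\theta,\iota_rh_\theta\iota_r\rangle$ has index two and the same limit set. It is free and preserves orientation.

\begin{thm}\label{thm screw}
The groups $\Gamma_{\theta,r}$ are geometrically finite. They form a real analytic uniform deformation of any one of them, and $1/2<\delta_r(\theta)<1$.
\begin{itemize}
\item[(N1)] For every $r$ there is $c>0$ such that $\delta_r(\theta)-\delta_r(0)\sim c|\theta|^{2\delta_r(0)-1}$ as $\theta\to0$. In particular, $\delta_r$ is not Lipschitz continuous.
\item[(N2)] If $\theta_0/2\pi$ is irrational, then for every $r$ and $N$ the function $\delta_r$ is of class $C^N$ on a neighborhood of $\theta_0$.
\item[(N3)] The following holds for all but countably many $r$. For every $\theta_0=2\pi p/q$ with $p,q$ coprime and $q\geq2$, there are a polynomial $\mathsf p$ and $c\neq0$ such that, with $\sigma:=2\delta_r(\theta_0)+2q-1$,
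\[
\delta_r(\theta_0+u)=\mathsf p(u)+c|u|^{\sigma}+o(|u|^{\sigma})\quad\text{as }u\to0 .
\]
\end{itemize}
For these $r$, the function $\delta_r$ is therefore infinitely differentiable at $\theta$ if and only if $\theta/2\pi$ is irrational. It is not $C^\infty$, let alone real analytic, on any interval.
\end{thm}

By Poincar\'e extension, Theorem \ref{thm screw} gives counterexamples in $\mathbb{H}^n$ for every $n\geq4$. It also shows that the exponent in (M1) is optimal for $k=1$. We do not prove optimality for each $k\geq2$, and we do not know whether the exceptional set in (N3) is empty.

Let us compare these theorems with earlier work. In the presence of cusps, real analyticity of $\delta$ was proved for quasifuchsian groups by Bray, Canary and Kao \cite[Corollary 5.3]{BCK}, and for certain one-parameter deformations by Huo and Shao \cite{HS}. Bray, Canary, Kao and Martone \cite{BCKM} proved that the entropy is analytic on cusped Hitchin components. In \cite{BCK} and on those components, the conjugacy classes of the parabolic elements do not vary. The index two subgroup of $\Gamma_{0,r}$ above is Fuchsian, so Theorem \ref{thm screw} shows that analyticity does not extend to arbitrary analytic families of cusped Anosov representations of a Fuchsian group.

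Failures of Ruelle's theorem were found by Astala and Zinsmeister \cite{AZ} for infinitely generated groups, and by Mayer and Zdunik \cite{MZ} for entire functions. We know of no earlier example among type-preserving deformations of geometrically finite groups. The exponent $2\delta-1$ has a precedent in the work of Havard and Zinsmeister \cite{HZ} on $z^2+c$, where it appears in the variable $\sqrt{1/4-c}$. There the parabolic point is destroyed by the perturbation, whereas here it persists.

Our method is modeled on Arima's study of parabolic rational maps \cite{Ar}. He passes to an induced system whose branches are indexed by the time spent near a parabolic point, and he applies the implicit function theorem to the equation saying that the induced pressure vanishes. (For this use of the implicit function theorem see also Stratmann and Urba\'nski \cite{SU}.) In his region of analyticity the return time has moments of all orders \cite[Lemma 4.3 and Theorem 4.8]{Ar}. We solve the corresponding equation at the parameter that gives the dimension. There only the moments of order less than $2\delta-k$ are guaranteed to be finite, and each derivative in $u$ costs one moment. For $k=1$, the threshold $\delta>1$ for differentiability is the analogue of the threshold for a finite mean return time in \cite[Theorem 5.3]{Ar}.

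In place of a Markov partition we use an expanding cover, as in Sullivan \cite{Su85}, with infinite families of branches at the cusps, as in Weisman \cite{We}. Transfer operators built from overlapping branches, and transfer operators on holomorphic functions, go back to Ruelle \cite{Ru76,Ru90}. Reading off a singularity of the pressure from the tail of an induced operator is familiar from Prellberg and Slawny \cite{PS}.

The paper is arranged as follows. Section \ref{sec groups} constructs the induced system, and Section \ref{sec thermo} studies its transfer operator. Theorem \ref{thm main} is proved in Section \ref{sec main}. Section \ref{sec screw} treats the groups $\Gamma_{\theta,r}$, and Theorem \ref{thm screw} is proved in Section \ref{sec proof screw}. Section \ref{sec jump} shows that uniformity cannot be dropped.

\textbf{Notations.} We write $A\ll B$ if $A\leq CB$ with $C$ independent of the branch and of the points involved. For non-integer $\beta$, the class $C^\beta$ consists of the $C^{\lfloor\beta\rfloor}$ maps whose top derivatives are H\"older continuous with exponent $\beta-\lfloor\beta\rfloor$. On $\C^d$ we denote by $|\cdot|$ the Hermitian norm and by $B(x,\epsilon)$ its open balls. We put $\langle\zeta,\zeta'\rangle:=\sum\zeta_i\zeta_i'$, $Q(\zeta):=\langle\zeta,\zeta\rangle$ and $I(\zeta):=\zeta/Q(\zeta)$. For a measure $\nu$ we put $\nu(f):=\int f\,d\nu$.

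\section{Geometrically finite groups}\label{sec groups}
In Sections \ref{sec groups}--\ref{sec main} we fix a uniform deformation $(\rho_u)$ of $\Gamma$. Poincar\'e extension to $\Mob(d+1)$ changes neither the limit sets nor our hypotheses. So after a conjugation we may assume that $\Lambda\subset\R^d$.

Recall the convergence property. Every sequence of distinct elements of a discrete group has a subsequence $(\gamma_n)$ for which there are points $a,b$ such that $\gamma_n\to a$ locally uniformly off $b$, and $\gamma_n^{-1}\to b$ locally uniformly off $a$. A point $y$ is conical if there are $\gamma_n$ and $a\neq b$ with $\gamma_ny\to a$ and $\gamma_nz\to b$ for all $z\neq y$. We use the following facts about non-elementary geometrically finite groups.
\begin{itemize}
\item[(F1)] Every point of $\Lambda$ is either conical or parabolic, and not both. At a conical point $y$ we have $\sup_\gamma|\gamma'(y)|=\infty$. The parabolic points form finitely many orbits, and the stabilizer of a parabolic point $p$ acts properly and cocompactly on $\Lambda\setminus\{p\}$. Every orbit in $\Lambda$ is dense. See \cite{Bo93}.
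\item[(F2)] We have $\delta>k/2$. There is a non-atomic probability measure $\nu$ with support $\Lambda$ such that $\nu(|\gamma'|^\delta f\circ\gamma)=\nu(f)$ for all $\gamma\in\Gamma$ and all bounded Borel functions $f$. See \cite{Su84,BJ,DOP}.
\item[(F3)] For each $u$ there is a homeomorphism $\xi_u$ from $\Lambda$ onto the limit set of $\rho_u(\Gamma)$ with $\xi_u\circ\gamma=\rho_u(\gamma)\circ\xi_u$. See \cite{Tu} or \cite[Theorem 9.4]{Bo12}.
\end{itemize}
The map $\rho_u(\gamma)$ and its conformal factor $|\rho_u(\gamma)'|$ are rational functions on $\R^d$. We use their holomorphic extensions, and we denote the extension of the conformal factor by $j_u(\gamma,\cdot)$.

\subsection{Dynamics near parabolic fixed points}
Let $p$ be a parabolic point with stabilizer $P$, and put $p_u:=c_u(\infty)$. After composing $c_u$ with a smooth family of similarities, we may assume that $c_u(x)=p_u+I(x)$. For $h\in P$ with $|h|$ large, put $R:=R_u(h)$, $a:=a_u(h)$ and $b:=a/|a|^2$. With $y:=I(\zeta-p_u)$ and $\Delta:=1+2\langle b,Ry\rangle+|b|^2Q(y)$, we have $Q(Ry+a)=|a|^2\Delta$. Hence
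\begin{equation}\label{eq cusp formula}
\rho_u(h)(\zeta)=p_u+\frac{b+|b|^2Ry}{\Delta},\qquad j_u(h,\zeta)=\frac{|a|^{-2}}{Q(\zeta-p_u)\,\Delta}.
\end{equation}
Writing $h$ as a product of $|h|$ generators and using the Leibniz rule, we find for every multi-index $\alpha$ that $\|\partial_u^\alpha R\|\ll|h|^{|\alpha|}$ and $|\partial_u^\alpha a|\ll|h|^{|\alpha|+1}$. Together with \eqref{eq uniform}, this gives
\begin{equation}\label{eq cusp derivative}
\|\partial_u^\alpha R\|\ll|h|^{|\alpha|},\qquad|\partial_u^\alpha b|\ll|h|^{|\alpha|-1},\qquad\Big|\partial_u^\alpha\log\frac{|a|}{|h|}\Big|\ll|h|^{|\alpha|}.
\end{equation}
Let $K\subset\Lambda\setminus\{p\}$ be compact. For small $u$ and large $|h|$, the maps in \eqref{eq cusp formula} are holomorphic on a fixed complex neighborhood of $K$, and there
\begin{equation}\label{eq cusp contraction}
|\rho_u(h)(\zeta)-p_u|\ll|h|^{-1},\qquad\|D\rho_u(h)(\zeta)\|\ll|h|^{-2}.
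\end{equation}

\subsection{Induced systems}
\begin{prop}\label{prop induced}
There are $\epsilon>0$, a neighborhood $\cU$ of $0$, a finite set $\Omega$ of parabolic points, and a countable family $(g_e,K_e,w_e,n_e)_{e\in E}$ with the following properties. Here $g_e\in\Gamma$, the set $K_e\subset\Lambda$ is compact, $w_e:\Lambda\to[0,1]$, and $n_e\geq1$.
\begin{itemize}
\item[(I1)] The functions $w_e$ are uniformly Lipschitz, and $w_e=0$ outside $K_e$. For $y\in\Lambda\setminus\Omega$ we have $\sum_ew_e(g_e^{-1}y)=1$.
\item[(I2)] For $u\in\cU$ and $x\in K_e$, the maps $\rho_u(g_e)$ and $\log j_u(g_e,\cdot)$ are holomorphic on $B(x,3\epsilon)$, and $\|D\rho_u(g_e)\|\leq1/4$ there. Moreover, $|\rho_u(g_e)(x)-g_ex|\leq\epsilon/4$.
\item[(I3)] For every $\alpha$, on these balls,
\[
|\partial_u^\alpha\rho_u(g_e)|+\big|\partial_u^\alpha\big(\log j_u(g_e,\cdot)+2\log n_e\big)\big|\ll n_e^{|\alpha|}.
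\]
\item[(I4)] We have $\sum_en_e^{-\sigma}<\infty$ for every $\sigma>k$.
\end{itemize}
\end{prop}

\begin{proof}
We attach a relatively open neighborhood $O_y$ to each $y\in\Lambda$.

If $y$ is conical, (F1) gives $g_y\in\Gamma$ with $|g_y'(g_y^{-1}y)|<1/4$. Take a compact neighborhood $K_y$ of $g_y^{-1}y$ in $\Lambda$ so small that, for all small $u$, the maps $\rho_u(g_y)$ and $\log j_u(g_y,\cdot)$ are holomorphic with $\|D\rho_u(g_y)\|\leq1/4$ on a complex neighborhood of $K_y$. Put $O_y:=g_y(\operatorname{Int}K_y)$.

Let $p$ be parabolic with stabilizer $P$. By (F1) there is a Lipschitz function $\psi_p\geq0$ on $\Lambda$, with compact support $K_p\not\ni p$, such that $\sum_{h\in P}\psi_p\circ h^{-1}=1$ on $\Lambda\setminus\{p\}$. Indeed, take a Lipschitz bump function whose translates have no common zero in $\Lambda\setminus\{p\}$, and divide it by the sum of these translates. By \eqref{eq cusp formula} and \eqref{eq cusp contraction}, there is $N_p$ such that the holomorphy and contraction requirements of the conical case hold for all $h\in P$ with $|h|\geq N_p$, on a fixed complex neighborhood of $K_p$. Put $O_p:=\Lambda\setminus\bigcup_{|h|<N_p}hK_p$.

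Choose a finite subcover, and a Lipschitz partition of unity $(\chi_y)$ subordinate to it. Let $\Omega$ be the set of parabolic points that index members of the subcover. A conical index $y$ contributes the single branch $(g_y,K_y,\chi_y\circ g_y,1)$. A point $p\in\Omega$ contributes the branches
\begin{equation}\label{eq cusp branch}
\big(h,\ K_p,\ (\chi_p\circ h)\psi_p,\ |h|\big),\qquad h\in P,\ |h|\geq N_p .
\end{equation}
The weights in \eqref{eq cusp branch} are uniformly Lipschitz, because the maps $h|_{K_p}$ are. Their contribution to $\sum_ew_e(g_e^{-1}y)$ is $\chi_p(y)$ if $y\neq p$, and $0$ if $y=p$. This proves (I1).

Take $\epsilon$ so small that the balls in (I2) lie in the finitely many complex neighborhoods used above. By \eqref{eq cusp contraction}, the last inequality of (I2) holds for all but finitely many $e$ as soon as $|p_u-p|\leq\epsilon/8$ for all $p\in\Omega$. For the remaining $e$ it holds after shrinking $\cU$. Property (I3) follows from \eqref{eq cusp formula} and \eqref{eq cusp derivative}. Property (I4) holds because $\#\{h\in P:|h|\leq n\}\ll n^k$.
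\end{proof}

An \emph{itinerary} of $y\in\Lambda$ is a sequence $y_0=y$, $y_n=g_{e_n}^{-1}y_{n-1}$ with $w_{e_n}(y_n)>0$. By the proof above, an itinerary can be prolonged unless it has reached a point $p\in\Omega$ with $\chi_p(p)=1$.

\begin{lemma}\label{lemma itinerary}
A point with an infinite itinerary is conical. Moreover, $|\xi_u(y)-y|\leq\epsilon/2$ for all $y\in\Lambda$ and $u\in\cU$.
\end{lemma}

\begin{proof}
Let $(y_n)$ be an infinite itinerary of $y$ and put $\gamma_n:=g_{e_1}\cdots g_{e_n}$. By (I2),
\[
\gamma_nB(y_n,\epsilon)\subset B(y,4^{-n}\epsilon),\qquad\rho_u(\gamma_n)B(y_n,\epsilon)\subset B(y,\epsilon/2).
\]
In particular, $(\gamma_n)$ leaves every finite set. Pass to a subsequence such that $y_n\to y_\infty$, $\gamma_n\to a$ off a point $b$, and $\rho_u(\gamma_n)\to a'$ off a point $b'$. Testing on a real point of $B(y_\infty,\epsilon/2)\setminus\{b,b'\}$, we get $a=y$ and $|a'-y|\leq\epsilon/2$. By (F3), $a'=\xi_u(y)$.

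For $z\neq y$ we have $\gamma_n^{-1}z\notin B(y_n,\epsilon)$ for large $n$. So $b\neq y_\infty$, and $y$ is conical. Finally, every non-parabolic point has an infinite itinerary and these points are dense, so the bound on $\xi_u$ holds on all of $\Lambda$.
\end{proof}

\section{Thermodynamic formalism for the induced system}\label{sec thermo}
Let $\cB$ be the Banach space of functions $F$ on $\Lambda\times B(0,\epsilon)$ that are holomorphic in the second variable and satisfy
\[
\|F\|:=\|F\|_\infty+\sup_{x\neq x',\,\eta}\frac{|F(x,\eta)-F(x',\eta)|}{|x-x'|}<\infty .
\]
For $x\in K_e$ put $\varphi_e(x,\eta):=\rho_u(g_e)(x+\eta)-g_ex$. By (I2), $|\varphi_e|\leq\epsilon/2$. For $u\in\cU$ and $s>k/2$ we define
\[
T_eF(x,\eta):=w_e(x)\,j_u(g_e,x+\eta)^s\,F\big(g_ex,\varphi_e(x,\eta)\big),\qquad\cL_{u,s}:=\sum_{e\in E}T_e ,
\]
where $T_eF(x,\cdot):=0$ for $x\notin K_e$. Note that the first argument $g_ex$ does not depend on $u$.

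\begin{lemma}\label{lemma smooth}
The maps $(u,s)\mapsto\cL_{u,s}$ and $(u,s)\mapsto\partial_s\cL_{u,s}$ are continuous in the operator norm. For $0<\beta<2\delta_0-k$, the first is of class $C^\beta$ near $(0,\delta_0)$.
\end{lemma}

\begin{proof}
We claim that, locally uniformly in $s$,
\begin{equation}\label{eq branch bound}
\|\partial_u^\alpha\partial_s^iT_e\|\ll n_e^{|\alpha|-2s}(1+\log n_e)^i .
\end{equation}
By the chain rule, $\partial_u^\alpha\partial_s^iT_eF$ is a finite sum of terms
\[
w_e(x)\,A(x+\eta)\,(\partial_\eta^\kappa F)\big(g_ex,\varphi_e(x,\eta)\big).
\]
Here $A$ is holomorphic on the balls $B(x,3\epsilon)$, and by (I3) it is bounded there by the right side of \eqref{eq branch bound}. Since $|\varphi_e|\leq\epsilon/2$, Cauchy's inequalities bound $\partial_\eta^\kappa F$, and its Lipschitz constants in both variables, by a multiple of $\|F\|$. They also bound the derivative of $A$. This gives the required supremum bound, and the required Lipschitz bound for $x,x'\in K_e$ with $|x-x'|\leq\epsilon$. If $|x-x'|>\epsilon$ we use the supremum bound. If $x'\notin K_e$ we use $w_e(x)\ll|x-x'|$. This proves \eqref{eq branch bound}.

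By Taylor's formula, $T_e$ is $C^\infty$ in the operator norm. Interpolating in \eqref{eq branch bound}, we see that its $C^\beta$ norm on a bounded region $s\geq s_1$ is $\ll n_e^{\beta-2s_1}(1+\log n_e)^{\beta+1}$. The lemma follows from (I4).
\end{proof}

We relate $\cL_{u,s}$ to the group $\rho_u(\Gamma)$. By Lemma \ref{lemma itinerary} we may define $\cR_u:\cB\to C(\Lambda)$ by $\cR_uF(x):=F(x,\xi_u(x)-x)$. Then $\cR_u\cL_{u,s}=L_{u,s}\cR_u$, where $L_{u,s}$ is the positive operator on $C(\Lambda)$ given by
\[
L_{u,s}f(x):=\sum_ew_e(x)\,j_u(g_e,\xi_u(x))^sf(g_ex).
\]
Let $\nu_u$ be the pull-back by $\xi_u$ of the measure that (F2) provides for $\rho_u(\Gamma)$. Since $\nu_u(\Omega)=0$, (I1) gives
\begin{equation}\label{eq conformal}
\nu_u(L_{u,\delta(u)}f)=\sum_e\int w_e(g_e^{-1}y)f(y)\,d\nu_u(y)=\nu_u(f).
\end{equation}
We put $\varrho(u,s):=\lim_n\|L_{u,s}^n1\|_\infty^{1/n}$, the spectral radius of $L_{u,s}$. Its logarithm plays the role of the induced pressure.

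\begin{prop}\label{prop spectrum}
Let $u\in\cU$ and $s>k/2$, and write $\varrho:=\varrho(u,s)$.
\begin{itemize}
\item[(i)] On $\cB$, and on every closed invariant subspace, the essential spectral radius of $\cL_{u,s}$ is at most $\varrho/4$.
\item[(ii)] If $F$ is an eigenfunction of $\cL_{u,s}$ whose eigenvalue has modulus greater than $\varrho/4$, then $\cR_uF\neq0$.
\item[(iii)] The spectral radius of $\cL_{u,s}$ is $\varrho$, and $\varrho-1$ has the sign of $\delta(u)-s$.
\end{itemize}
\end{prop}

\begin{proof}
We omit $u$ and $s$ from the notation. The function $\cL^nF(x,\eta)$ is a sum, over words of length $n$ in $E$, of terms $W(x)J(x,\eta)F(gx,\varphi(x,\eta))$. Here $g$ is the product of the elements $g_e$ of the word, $W$ is the product of the weights, and $J$ is the product of the factors $j^s$.

Suppose that $W(x)\neq0$. By (I2), after $i$ steps the images of $x+\eta$ and $\xi_u(x)$ are at distance at most $2\cdot4^{-i}\epsilon$. By (I3) and Cauchy's inequalities, the functions $\log j_u(g_e,\cdot)$ are uniformly Lipschitz on the balls of radius $\epsilon$ involved. Hence $|J(x,\eta)|\leq CJ(x,\xi_u(x)-x)$ with $C$ independent of $n$, and so
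\begin{equation}\label{eq distortion}
\sum|W(x)J(x,\eta)|\leq C\|L^n1\|_\infty .
\end{equation}

Let $\|F\|_{\mathrm w}$ be the supremum of $|F|$ on $\Lambda\times B(0,3\epsilon/4)$. We compare the terms at $x$ and $x'$ as in Lemma \ref{lemma smooth}. If $|x-x'|\leq\epsilon$ and $W(x)W(x')\neq0$, then $|gx-gx'|\leq4^{-n}|x-x'|$. Changing the first argument of $F$ is the only step that involves the Lipschitz constant of $F$. All other differences are bounded by $\|F\|_{\mathrm w}|x-x'|$ times constants that are summable over the words of length $n$. By \eqref{eq distortion},
\[
\|\cL^nF\|\leq C4^{-n}\|L^n1\|_\infty\|F\|+C_n\|F\|_{\mathrm w}.
\]
The unit ball of $\cB$ is totally bounded for $\|\cdot\|_{\mathrm w}$ by the Arzel\`a--Ascoli theorem. Hennion's theorem \cite{He} states that, under this compactness, an inequality $\|\cL^nF\|\leq r_n\|F\|+C_n\|F\|_{\mathrm w}$ bounds the essential spectral radius by $\liminf r_n^{1/n}$. This proves (i).

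If $\cR_uF=0$, then $F(gx,\cdot)$ vanishes at the point $\xi_u(gx)-gx$, which is within $2\cdot4^{-n}\epsilon$ of $\varphi(x,\eta)$. So $\|\cL^nF\|_\infty\leq C4^{-n}\|L^n1\|_\infty\|F\|_\infty$ by \eqref{eq distortion}, and (ii) follows.

The spectral radius of $\cL$ is at least $\varrho$, because $\cR_u\cL^n1=L^n1$. If it exceeds $\varrho/4$, then by (i) and (ii) it is the modulus of an eigenvalue of $L$. So it equals $\varrho$.

Now let $s=\delta(u)$. By \eqref{eq conformal} we have $\varrho\geq1$, so $L$ has an eigenfunction $f$ whose eigenvalue has modulus $\varrho$. Integrating $\varrho|f|\leq L|f|$ against $\nu_u$, which has full support, gives $\varrho=1$. Finally, $j_u(g_e,\xi_u(x))\leq1/4$ on $K_e$, so $\varrho(u,s')\leq4^{s-s'}\varrho(u,s)$ whenever $s'>s$. This proves (iii).
\end{proof}

\begin{lemma}\label{lemma continuous}
The function $\delta$ is continuous at $0$, and hence near $0$.
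\end{lemma}

\begin{proof}
If $s>\delta_0$, then $\cL_{0,s}$ has spectral radius less than $1$. If $k/2<s<\delta_0$, then $\cL_{0,s}$ has an isolated eigenvalue of modulus greater than $1$. Both properties persist for small $u$ by Lemma \ref{lemma smooth}, so Proposition \ref{prop spectrum} (iii) gives continuity at $0$. The same argument applies with any nearby parameter as base point.
\end{proof}

We have not arranged that the induced system is irreducible, so we pass to a subsystem. Call a non-empty relatively open set $Y\subset\Lambda$ \emph{stable} if $w_e(x)>0$ and $g_ex\in Y$ imply $x\in Y$. In that case
\[
\cB_Y:=\{F\in\cB:F(x,\cdot)=0\text{ for }x\notin Y\}
\]
is a closed subspace invariant under every $T_e$. The functional $\nu_u\circ\cR_u$ does not vanish on $\cB_Y$. So by \eqref{eq conformal},
\begin{equation}\label{eq one in spectrum}
1\text{ belongs to the spectrum of }\cL_{u,\delta(u)}|_{\cB_Y}\text{ for all }u\in\cU .
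\end{equation}

\begin{prop}\label{prop simple}
There is a stable set $Y$ for which $1$ is an isolated and algebraically simple eigenvalue of $\cL_{0,\delta_0}|_{\cB_Y}$. Its eigenfunction $H$ can be chosen so that $f:=\cR_0H$ satisfies $f\geq0$ and $\nu_0(f)=1$. The set $\{f>0\}$ is stable, and $\nu_0(\cR_0\,\partial_s\cL_{0,\delta_0}H)<0$.
\end{prop}

\begin{proof}
Write $\cL:=\cL_{0,\delta_0}$ and $L:=L_{0,\delta_0}$. The set $\Lambda$ is stable. For every stable $Y$, Proposition \ref{prop spectrum} and \eqref{eq one in spectrum} show that $1$ is an isolated eigenvalue on $\cB_Y$, with an eigenspace of finite dimension $m(Y)\geq1$. Choose $Y$ with $m(Y)$ minimal.

We claim that a real function $g\in C(\Lambda)$ with $Lg=g$ and $g=0$ outside $Y$ cannot change sign. Its positive and negative parts satisfy $Lg^\pm\geq g^\pm$, and integration against $\nu_0$ shows that equality holds. If both parts were non-zero, the sets $Y^\pm:=\{g^\pm>0\}$ would be disjoint stable subsets of $Y$. Then $m(Y^+)+m(Y^-)\leq m(Y)$, which contradicts minimality.

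Apply the claim to the real and imaginary parts of $\cR_0F$, where $F\in\cB_Y$ is an eigenfunction for the eigenvalue $1$. By Proposition \ref{prop spectrum} (ii), we get $\nu_0(\cR_0F)\neq0$. So $m(Y)=1$. There is no Jordan block, because $\nu_0\circ\cR_0$ vanishes on the range of $\cL-1$. If we normalize $H$ by $\nu_0(f)=1$, the claim gives $f\geq0$. The set $\{f>0\}$ is stable since $Lf=f$. Finally,
\[
\nu_0(\cR_0\,\partial_s\cL_{0,\delta_0}H)=\sum_e\nu_0\big(w_e|g_e'|^{\delta_0}\log|g_e'|\;f\circ g_e\big)\leq-\log4 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{sec main}
The following form of the implicit function theorem is used again in Section \ref{sec proof screw}.

\begin{lemma}\label{lemma implicit}
Let $\cL(u,s)$ be bounded operators on a complex Banach space, with $\cL$ and $\partial_s\cL$ continuous near $(0,\delta_0)\in\R^l\times\R$. Assume that $1$ is an isolated and algebraically simple eigenvalue of $\cL(0,\delta_0)$, with eigenvector $H$ and eigenfunctional $\mu$ normalized by $\mu(H)=1$, and that $\chi:=-\mu(\partial_s\cL(0,\delta_0)H)>0$. Let $\delta$ be a continuous function such that $\delta(0)=\delta_0$ and $1$ lies in the spectrum of $\cL(u,\delta(u))$.
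\begin{itemize}
\item[(i)] If $\cL$ is of class $C^\beta$, or real analytic, then so is $\delta$ near $0$.
\item[(ii)] Let $l=1$, $\kappa\in\R$ and $\sigma:=2\delta_0+\kappa>0$. Assume that, as $(u,s)\to(0,\delta_0)$,
\[
\cL(u,s)=A(u,s)+|u|^{2s+\kappa}(S+o(1)),
\]
where $A$ is of class $C^\beta$ with $\beta>\max\{1,\sigma\}$ and $\mu(SH)$ is real. Then, for a polynomial $\mathsf p$ of degree at most $\sigma$,
\[
\delta(u)=\mathsf p(u)+\chi^{-1}\mu(SH)\,|u|^\sigma+o(|u|^\sigma).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By analytic perturbation theory \cite{Ka}, every operator $T$ near $\cL(0,\delta_0)$ has exactly one spectral point $\lambda(T)$ near $1$. The function $\lambda$ is analytic, and its derivative at $\cL(0,\delta_0)$ is $T\mapsto\mu(TH)$. For small $u$ we thus have $\operatorname{Re}\lambda(\cL(u,\delta(u)))=1$, while $\partial_s\operatorname{Re}\lambda(\cL(u,s))$ is close to $-\chi$. Assertion (i) follows from the implicit function theorem if $\beta\geq1$ or in the analytic case, and from the mean value theorem if $\beta<1$.

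For (ii), note that $A(0,s)=\cL(0,s)$. Let $\tilde\delta$ be the $C^\beta$ solution of $\operatorname{Re}\lambda(A(u,\tilde\delta(u)))=1$ with $\tilde\delta(0)=\delta_0$. We have
\[
1=\operatorname{Re}\lambda\big(A(u,\delta(u))\big)+|u|^{2\delta(u)+\kappa}(\mu(SH)+o(1)).
\]
By the mean value theorem, $\delta(u)-\tilde\delta(u)=|u|^{2\delta(u)+\kappa}(\chi^{-1}\mu(SH)+o(1))$. In particular, $\delta(u)-\delta_0$ is bounded by a positive power of $|u|$, so $|u|^{2\delta(u)+\kappa}\sim|u|^\sigma$. Taylor's formula for $\tilde\delta$ completes the proof.
\end{proof}

\emph{Proof of (M1).} By Lemmas \ref{lemma smooth} and \ref{lemma continuous}, \eqref{eq one in spectrum} and Proposition \ref{prop simple}, we may apply Lemma \ref{lemma implicit} (i) to $\cL_{u,s}|_{\cB_Y}$ with $\mu:=\nu_0\circ\cR_0$. \qed

\medskip
For the rest of this section we assume the hypotheses of (M2). Let $p\in\Omega$, let $h$ generate its stabilizer, and write $R_u:=R_u(h)$, $X:=\frac{d}{du}R_u|_{u=0}$ and $a_m(u):=a_u(h^m)$. For a large fixed $N$ we define
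\[
G_p(u,s):=\sum_{|m|\geq N}|a_m(u)|^{-2s}.
\]
We first show that this Poincar\'e series carries the least regular part of $\cL_{u,s}$.

\begin{lemma}\label{lemma decomposition}
For every $\beta<2\delta_0$, near $(0,\delta_0)$ we have
\[
\cL_{u,s}=A_0(u,s)+\sum_{p\in\Omega}G_p(u,s)\Pi_p(u,s),
\]
where $A_0$ is of class $C^\beta$, and $\Pi_p$ is the $C^\infty$ family
\[
\Pi_p(u,s)F(x,\eta):=\chi_p(p)\psi_p(x)\,Q(x+\eta-p_u)^{-s}F(p,p_u-p).
\]
All these operators preserve $\cB_Y$.
\end{lemma}

\begin{proof}
Consider the branch $h^m$ in \eqref{eq cusp branch}. In the definition of its operator $T_{h^m}$, substitute the right sides of \eqref{eq cusp formula}, omit the factor $|a|^{-2s}$, and regard $R\in O(d)$ and the small vector $b$ as free variables. Call the resulting operator $S_m(u,s,R,b)$. As in Lemma \ref{lemma smooth}, for large $|m|$ it is smooth in all its variables, with bounds independent of $m$. At $b=0$ it does not depend on $R$, and it sends $F$ to
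\[
\chi_p(h^mx)\psi_p(x)\,Q(x+\eta-p_u)^{-s}F(h^mx,p_u-h^mx).
\]
By \eqref{eq cusp contraction}, the map $x\mapsto h^mx-p$ has Lipschitz norm $\ll|m|^{-1}$ on $K_p$. So $S_m(u,s,R,0)-\Pi_p(u,s)$ is $O(|m|^{-1})$, together with all its derivatives in $(u,s)$. Next,
\[
S_m(u,s,R,b)-S_m(u,s,R,0)=\int_0^1\partial_bS_m(u,s,R,\tau b)\,b\,d\tau .
\]
We now insert the actual values of $R$ and $b$ and use \eqref{eq cusp derivative}. This gives
\[
T_{h^m}=|a_m(u)|^{-2s}\big(\Pi_p(u,s)+E_m(u,s)\big),\qquad\|\partial_u^i\partial_s^{i'}E_m\|\ll|m|^{i-1}.
\]
By \eqref{eq cusp derivative} and interpolation, $\sum_m|a_m|^{-2s}E_m$ is of class $C^\beta$ near $(0,\delta_0)$ if $\beta<2\delta_0$. The finitely many remaining branches are $C^\infty$. Finally, $\Pi_p=\lim_m|a_m|^{2s}T_{h^m}$ preserves $\cB_Y$, and hence so does $A_0$.
\end{proof}

\begin{lemma}\label{lemma series}
There is $\mathcal I_p\geq0$ such that, as $(u,s)\to(0,\delta_0)$,
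\[
G_p(u,s)=|a_1(u)|^{-2s}\sum_{|m|\geq N}|m|^{-2s}+|u|^{2s-1}(\mathcal I_p+o(1)).
\]
Moreover, $\mathcal I_p>0$ if and only if $Xa_1(0)\neq0$.
\end{lemma}

\begin{proof}
We have $|a_{-m}|=|a_m|$. For $m\geq N$ we have $a_m=\sum_{i=0}^{m-1}R_u^ia_1$, so $q_m:=|a_m|/(m|a_1|)\leq1$. By \eqref{eq uniform}, $q_m$ is bounded away from $0$. Since
\[
\langle R_u^ia_1,a_1\rangle=|a_1|^2-\tfrac12|R_u^ia_1-a_1|^2\geq|a_1|^2(1-Ci^2u^2),
\]
we also have $q_m^2\geq1-Cm^2u^2$. Hence $0\leq q_m^{-2s}-1\ll\min\{1,m^2u^2\}$. As $u\to0$ and $m|u|\to\tau>0$, the number $q_m$ tends to
\[
q(\tau):=\frac1{|a_1(0)|}\Big|\int_0^1e^{t\tau X}a_1(0)\,dt\Big| .
\]
The sign of $u$ plays no role here, because $e^{-\tau X}$ is orthogonal. The difference between $G_p$ and the first term in the statement is
\[
2|a_1(u)|^{-2s}|u|^{2s-1}\sum_{m\geq N}|u|\,(m|u|)^{-2s}(q_m^{-2s}-1).
\]
The sum is a Riemann sum. Since $1<2\delta_0<3$, dominated convergence gives the expansion with
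\[
\mathcal I_p=2|a_1(0)|^{-2\delta_0}\int_0^\infty\tau^{-2\delta_0}\big(q(\tau)^{-2\delta_0}-1\big)\,d\tau .
\]
By strict convexity of the Euclidean ball, $q\equiv1$ if and only if $e^{tX}a_1(0)$ is constant in $t$, that is, if and only if $Xa_1(0)=0$.
\end{proof}

\emph{Proof of (M2).} Choose $\beta$ with $\max\{1,2\delta_0-1\}<\beta<2\delta_0$. By Lemmas \ref{lemma decomposition} and \ref{lemma series}, Lemma \ref{lemma implicit} (ii) applies on $\cB_Y$ with $\kappa=-1$ and $S=\sum_p\mathcal I_p\Pi_p(0,\delta_0)$. Since $2\delta_0-1<2$, we obtain the stated expansion, and $c$ is a positive multiple of
\[
\mu(SH)=\sum_{p\in\Omega}\mathcal I_p\,\chi_p(p)f(p)\int\psi_p(x)|x-p|^{-2\delta_0}\,d\nu_0(x).
\]
Every term is non-negative and every integral is positive. If no maximal parabolic subgroup is twisted, then all $\mathcal I_p$ vanish and $c=0$.

Suppose that some $P$ is twisted. The orbit of its fixed point is dense, so it meets the stable set $\{f>0\}$ at some point $y$. Any itinerary of $y$ stays in this orbit and in $\{f>0\}$, and it is finite by Lemma \ref{lemma itinerary}. A maximal one therefore ends at a point $p\in\Omega$ with $\chi_p(p)=1$ and $f(p)>0$. The stabilizer of $p$ is conjugate to $P$, so $\mathcal I_p>0$. Hence $c>0$. \qed

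\section{Thermodynamic formalism for groups with a screw motion}\label{sec screw}
Let $0<r<1/10$, let $\iota:=\iota_r$, and let $\mathsf B$ be the closed ball of radius $r$ about $0$ in $\R^3$. For a Euclidean isometry $h$ of $\R^3$ we put $a_m:=h^m(0)$ and $f_m:=\iota\circ h^m$.

\begin{lemma}\label{lemma combination}
Assume that $|a_m|\geq1/2$ for all $m\neq0$ and that $|a_m|\to\infty$. Then $\Gamma:=\langle h,\iota\rangle$ is the free product $\langle h\rangle*\langle\iota\rangle$ and is geometrically finite. Its maximal parabolic subgroups are the conjugates of $\langle h\rangle$. There is a probability measure $\nu$ on $\mathsf B$ such that
\begin{equation}\label{eq screw conformal}
\sum_{m\neq0}\nu\big(|f_m'|^\delta F\circ f_m\big)=\nu(F)\quad\text{for all }F\in C(\mathsf B).
\end{equation}
In particular,
\begin{equation}\label{eq bounds}
\sum_{m\neq0}\Big(\frac r{|a_m|+r}\Big)^{2\delta}\leq1\leq\sum_{m\neq0}\Big(\frac r{|a_m|-r}\Big)^{2\delta}.
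\end{equation}
\end{lemma}

\begin{proof}
The balls $h^m\mathsf B$ are pairwise disjoint and accumulate only at $\infty$. For $m\neq0$, the map $f_m$ sends $\mathsf B$ into $\frac14\mathsf B$, and $|f_m'|\leq1/16$ on $\mathsf B$. Every reduced word containing $\iota$ sends the complement of $\bigcup_mh^m\mathsf B$ into $\bigcup_mh^m\mathsf B$. So $\Gamma$ is the free product, it is discrete, and the stabilizer of $\infty$ is $\langle h\rangle$.

The limit set $\Lambda$ is the closure of $\Gamma\infty$, so it lies in $\{\infty\}\cup\bigcup_mh^m(\frac14\mathsf B)$. Hence $\langle h\rangle$ acts cocompactly on $\Lambda\setminus\{\infty\}$, and
\begin{equation}\label{eq self similar}
\Lambda\cap\mathsf B=\{0\}\sqcup\bigsqcup_{m\neq0}f_m(\Lambda\cap\mathsf B).
\end{equation}
A point of $\Lambda\cap\mathsf B$ outside $\Gamma\infty$ lies in $f_{m_1}\cdots f_{m_n}(\Lambda\cap\mathsf B)$ for all $n$ and a suitable sequence $(m_n)$. It is conical by the argument of Lemma \ref{lemma itinerary}. So every limit point is conical or a bounded parabolic point in $\Gamma\infty$, and $\Gamma$ is geometrically finite \cite{Bo93}.

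In the present coordinates, (F2) gives a non-atomic conformal measure on $\Lambda\setminus\{\infty\}$ that is finite on bounded sets. Let $\nu$ be its normalized restriction to $\mathsf B$. Then \eqref{eq screw conformal} follows from \eqref{eq self similar}. Taking $F=1$ gives \eqref{eq bounds}.
\end{proof}

From now on, until the end of Section \ref{sec proof screw}, we take $h=h_\theta$. Then $|a_m|\geq|m|$. By Lemma \ref{lemma combination}, the groups $\Gamma_{\theta,r}$ form a uniform deformation of any one of them, with $c_u=\mathrm{id}$. So $\delta_r(\theta)$ is continuous in $(\theta,r)$ by Lemma \ref{lemma continuous}. We have $\delta_r(\theta)>1/2$ by (F2). We have $\delta_r(\theta)<1$ by \eqref{eq bounds}, because $2\sum_{m\geq1}r^2(m-r)^{-2}<1$.

Let $D:=B(0,1/8)\subset\C^3$. For $x\in D$ and $m\neq0$ we have $|Q(h^mx)/|a_m|^2-1|\leq17/64$. Hence $f_m(x)=r^2I(h^mx)$ is holomorphic on $D$, with values in $B(0,1/16)$. For $s>1/2$ we define
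\[
\mathcal M_{\theta,r,s}F(x):=\sum_{m\neq0}r^{2s}Q(h^mx)^{-s}F(f_mx)
\]
on the space $H^\infty(D)$ of bounded holomorphic functions. This operator is compact by Montel's theorem. It is real analytic in $(r,s)$ for fixed $\theta$, and both it and its $s$-derivative are continuous in $(\theta,r,s)$.

\begin{prop}\label{prop screw spectrum}
Let $\delta:=\delta_r(\theta)$ and $\mathcal M:=\mathcal M_{\theta,r,\delta}$. Then $1$ is an isolated and algebraically simple eigenvalue of $\mathcal M$, with eigenfunctional $\nu$ and eigenfunction
\[
H(x):=\sum_{m\neq0}\int Q(h^mx-y)^{-\delta}\,d\nu(y).
\]
We have $H>0$ on $\mathsf B$ and $\nu(\partial_s\mathcal M_{\theta,r,\delta}H)<0$. Moreover, for all $x\in\R^3\setminus\mathsf B$,
\begin{equation}\label{eq potential}
|\iota'(x)|^\delta H(\iota x)=\int|x-y|^{-2\delta}\,d\nu(y).
\end{equation}
\end{prop}

\begin{proof}
The series defining $H$ converges in $H^\infty(D)$, and $H(x)=\sum_{m\neq0}\int|x-h^my|^{-2\delta}d\nu(y)$ for $x\in\mathsf B$. The identity $|\iota x-\iota x'|^2=|\iota'(x)||\iota'(x')||x-x'|^2$ with $x'=f_my$ gives
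\[
|\iota'(x)|^\delta\,|\iota x-h^my|^{-2\delta}=|f_m'(y)|^\delta\,|x-f_my|^{-2\delta}.
\]
We sum over $m$, integrate, and apply \eqref{eq screw conformal} to obtain \eqref{eq potential}. Applying \eqref{eq potential} at the points $h^mx$ and summing gives $\mathcal MH=H$ on $\mathsf B$, and hence on $D$.

Suppose that $\mathcal MF=F$, and let $g$ be the real or imaginary part of $F/H$ on $\mathsf B$. Then $g(x)$ is an average of the values $g(f_mx)$ with strictly positive weights. So if $g$ has a maximum or a minimum at $x$, it has one at every $f_1^n(x)$, and therefore at the fixed point of $f_1$. Thus $g$ is constant and $F$ is a multiple of $H$. There is no Jordan block since $\nu(H)>0$, and the eigenvalue is isolated by compactness. The sign of $\nu(\partial_s\mathcal M_{\theta,r,\delta}H)$ follows from $|f_m'|<1$ on $\mathsf B$.
\end{proof}

Hence Lemma \ref{lemma implicit} applies to $\mathcal M$ at every parameter, with $\mu=\nu/\nu(H)$.

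\section{Proof of Theorem \ref{thm screw}}\label{sec proof screw}
The assertions that precede (N1) were proved in Section \ref{sec screw}. At $\theta=0$ we have $R_0(h)=\mathrm{id}$ and $a_0(h)=(1,1)$, so $Xa_0(h)=(i,0)\neq0$. Thus $\langle h\rangle$ is twisted. Since $2\delta_r(0)-1<1$, (N1) follows from (M2).

We now fix $r$ and $\theta_0\notin2\pi\Z$. For $\theta$ near $\theta_0$, the map $h_\theta$ is a screw motion about the axis $\{o\}\times\R$, where $o:=1/(1-e^{i\theta})$. For small real $v\neq0$ and $|\omega|=1$ we put
\[
\mathsf k(z,t):=\big(o+\omega(z-o),\ t+1/v\big).
\]
Thus $\mathsf k=h^m$ when $v=1/m$ and $\omega=e^{im\theta}$. Let $V(\theta,s;v,\omega)$ be the operator on $H^\infty(D)$ given by
\[
VF(x):=r^{2s}\big(v^2Q(\mathsf kx)\big)^{-s}F(\iota\mathsf kx).
\]
For large $|m|$, the $m$-th term of $\mathcal M_{\theta,r,s}$ is $|m|^{-2s}V(\theta,s;1/m,e^{im\theta})$. The next lemma shows that each harmonic of $\omega$ costs two powers of $v$.

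\begin{lemma}\label{lemma harmonics}
The family $V$ extends real analytically to $v=0$, and
\[
V(\theta,s;v,\omega)=\sum_{n\geq0}\ \sum_{|j|\leq n/2}V_{n,j}(\theta,s)\,v^n\omega^j
\]
with real analytic operator-valued coefficients. For $\delta=\delta_r(\theta)$ and $q\geq1$,
\begin{equation}\label{eq moment}
\nu\big(V_{2q,\pm q}(\theta,\delta)H\big)=\frac{\delta(\delta+1)\cdots(\delta+q-1)}{q!}\,|M_q|^2,
\end{equation}
where $M_q:=\int(z-o)^q\,d\nu(z,t)$.
\end{lemma}

\begin{proof}
On $\C^3$ we use the coordinates $(z,z^*,t)$, where $z^*=\bar z$ at real points. Put $w:=z-o$ and $w^*:=z^*-\bar o$. Then
\begin{align*}
v^2Q(\mathsf kx)&=(1+vt)^2+v^2(|o|^2+ww^*)+v^2\omega\,\bar ow+v^2\omega^{-1}ow^*,\\
\iota\mathsf kx&=\frac{r^2}{v^2Q(\mathsf kx)}\big(v^2o+v^2\omega w,\ v^2\bar o+v^2\omega^{-1}w^*,\ v+v^2t\big).
\end{align*}
So $V$ is a holomorphic operator-valued function of the three variables $v$, $v^2\omega$ and $v^2\omega^{-1}$ near $0$, jointly analytic with $(\theta,s)$. This gives the expansion.

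For $x=(z,t)\in\mathsf B$, write $y=(z',t')$ and $w':=z'-o$. By \eqref{eq potential},
\[
VH(x)=\int\Big[(1+v(t-t'))^2+v^2(|w|^2+|w'|^2)-v^2\omega\,w\overline{w'}-v^2\omega^{-1}\bar ww'\Big]^{-\delta}d\nu(y).
\]
The only monomial in $v$, $v^2\omega$ and $v^2\omega^{-1}$ that equals $v^{2q}\omega^q$ is $(v^2\omega)^q$. Its coefficient in the integrand is $\delta(\delta+1)\cdots(\delta+q-1)(w\overline{w'})^q/q!$. Integration in $y$ and $x$ gives \eqref{eq moment} for the sign $+$. The other sign follows by complex conjugation.
\end{proof}

Fix $N\geq1$. By Lemma \ref{lemma harmonics}, $V$ is the sum of its terms with $n<N$ and a remainder $v^NW(\theta,s;v,\omega)$ with $W$ smooth. The derivatives of order at most $N$ in $(\theta,s)$ of $|m|^{-2s}m^{-N}W(\theta,s;1/m,e^{im\theta})$ are $O(|m|^{-2s}\log^N|m|)$, which is summable. Hence, near $(\theta_0,\delta_r(\theta_0))$,
\begin{equation}\label{eq expansion}
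\mathcal M_{\theta,r,s}=A_N(\theta,s)+\sum_{n<N}\ \sum_{|j|\leq n/2}V_{n,j}(\theta,s)\,Z_n(j\theta,s),
\end{equation}
where $A_N$ is of class $C^N$ and
\[
Z_n(\phi,s):=\sum_{m\neq0}|m|^{-2s}m^{-n}e^{im\phi}=\mathrm{Li}_{2s+n}(e^{i\phi})+(-1)^n\,\mathrm{Li}_{2s+n}(e^{-i\phi}).
\]
We recall two facts about the polylogarithm \cite[\S25.12]{DLMF}. First, $\mathrm{Li}_a(e^{i\phi})$ is real analytic in $(a,\phi)$ for $a>1$ and $\phi\notin2\pi\Z$. Second, for non-integer $a>1$ and $|\phi|<2\pi$,
\begin{equation}\label{eq polylog}
\mathrm{Li}_a(e^{i\phi})=\boldsymbol\Gamma(1-a)(-i\phi)^{a-1}+\sum_{n\geq0}\boldsymbol\zeta(a-n)\frac{(i\phi)^n}{n!},
\end{equation}
where $\boldsymbol\Gamma$ and $\boldsymbol\zeta$ are the gamma and zeta functions, and the series is analytic in $(a,\phi)$. The terms of \eqref{eq expansion} with $j=0$ are real analytic.

\medskip
\emph{Proof of (N2).} If $\theta_0/2\pi$ is irrational, then $j\theta\notin2\pi\Z$ for $0<|j|\leq N$ and $\theta$ near $\theta_0$. So the double sum in \eqref{eq expansion} is real analytic there, and $\mathcal M$ is of class $C^N$. Lemma \ref{lemma implicit} (i) applies. \qed

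\medskip
\emph{Proof of (N3).} Let $\theta_0=2\pi p/q$ and $\theta=\theta_0+u$, put $\delta:=\delta_r(\theta_0)$, and take $N=2q+2$. The only terms of the double sum in \eqref{eq expansion} that can fail to be analytic have $j=\pm q$ and $n\in\{2q,2q+1\}$. Since $1<2s<2$ for $s$ near $\delta$, formula \eqref{eq polylog} applies to them. For $n=2q+1$ the non-analytic part is $O(|u|^{2s+2q})$. For $n=2q$, the non-analytic part of $Z_{2q}(\pm q\theta,s)$ is
\[
2\,\boldsymbol\Gamma(1-2s-2q)\sin(\pi(s+q))\,|qu|^{2s+2q-1}.
\]
So Lemma \ref{lemma implicit} (ii) applies with $\kappa=2q-1$ and
\[
S=2\,\boldsymbol\Gamma(1-2\delta-2q)\sin(\pi(\delta+q))\,q^{2\delta+2q-1}\big(V_{2q,q}+V_{2q,-q}\big)(\theta_0,\delta).
\]
The scalar factor is non-zero because $1/2<\delta<1$. By \eqref{eq moment}, the expansion in (N3) holds for every $r$, and $c\neq0$ if and only if $M_q\neq0$.

It remains to study $M_q$ as a function of $r\in(0,1/10)$, with $\theta_0$ fixed. By Lemma \ref{lemma implicit} (i), the function $r\mapsto\delta_r(\theta_0)$ is real analytic. Hence so is the spectral projection $\mathcal P_r$ of $\mathcal M_{\theta_0,r,\delta_r(\theta_0)}$ for the eigenvalue $1$. Since $\nu(F)=(\mathcal P_rF)(0)/(\mathcal P_r1)(0)$, the moment $M_q$ is real analytic in $r$. The measure $\nu$ is supported in $\mathsf B$, so $M_q\to(-o)^q\neq0$ as $r\to0$. Thus $M_q$ has at most countably many zeros. Taking the union over the countably many $\theta_0$ proves (N3).

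The exponents in (N1) and (N3) are not integers, and $\delta_r$ is $2\pi$-periodic. So the final assertion of Theorem \ref{thm screw} follows from (N1)--(N3) and Taylor's formula. \qed

\section{Necessity of the uniformity condition}\label{sec jump}
We end with a deformation in which a cusp of rank one has a geometric limit of rank two.

\begin{prop}\label{prop jump}
Fix $0<r<1/10$. For $|u|<1/2$ let $\tilde h_u(z,t):=(e^{iu}z+1,\ t+u)$. The groups $\langle\tilde h_u,\iota_r\rangle$ form a real analytic deformation, and its dimension satisfies $\delta(0)<1<\delta(u)$ for all small $u>0$.
\end{prop}

\begin{proof}
Put $a_m:=\tilde h_u^m(0)$. For $u\neq0$,
\[
|a_m|^2=\frac{\sin^2(mu/2)}{\sin^2(u/2)}+m^2u^2,
\]
and $|a_m|=|m|$ for $u=0$. If $|mu|\geq1$ then $|a_m|\geq1$, and otherwise $|a_m|\geq|m|/2$. So Lemma \ref{lemma combination} applies, and the groups form a deformation. As in Section \ref{sec screw}, we have $\delta(0)<1$.

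For $(i,j)\in\Z^2\setminus\{0\}$ and $u>0$, put $m:=\lfloor2\pi j/u\rfloor+i$. Then $|mu-2\pi j|\leq(|i|+1)u$, and so $|a_m|+r\leq C(|i|+|j|)$ with an absolute constant $C$. For any finite set of pairs $(i,j)$, these integers $m$ are distinct and non-zero when $u$ is small. If $\delta(u)\leq1$ along a sequence $u\downarrow0$, then \eqref{eq bounds} would give
\[
\sum_{(i,j)\neq0}\frac{r^2}{C^2(|i|+|j|)^2}\leq1 .
\]
This is impossible, because the series diverges.
\end{proof}

\end{document}
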